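\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sM}{\mathsf M}
\newcommand{\E}{\mathbb E}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Div}{Div}
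\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Global solutions to the MHD system with space-time white noise]{Global solutions to the three-dimensional magnetohydrodynamics system forced by space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-dimensional magnetohydrodynamics system forced by space-time white noise is known to be locally well-posed. We prove a priori bounds for its regularizations which are uniform in time and in the regularization. Consequently, the local solution extends to a global one which is a limit of regularized solutions and is regular outside a small set of times, and stationary solutions exist. The two diffusivities and the covariance of the two noises are arbitrary, so the Navier-Stokes equations are included. The main idea is to transport each frequency block of the noise by the unknown solution; by Galilean invariance this does not change its size.
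\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The equations of a viscous fluid have weak solutions for all time because they dissipate energy. This mechanism, found by Leray \cite{L34}, survives a random force which is white in time and sufficiently smooth in space \cite{FG95,SS99}. It is much less clear that it survives space-time white noise (STWN), a forcing used in the physics of turbulence (e.g., \cite{CT92}). The solution is then a distribution, its energy is infinite, and even the non-linear term needs a definition. Regularity structures \cite{H14} and paracontrolled distributions \cite{GIP15} provide such a definition, but by themselves they give solutions only for a short time.

We consider the magnetohydrodynamics (MHD) system on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ with $\nu,\eta>0$:
\begin{equation}\label{mhd}
\begin{aligned}
&\partial_tu+(u\cdot\nabla)u+\nabla\pi=\nu\Delta u+(b\cdot\nabla)b+\xi^u, &&\nabla\cdot u=0,\\
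&\partial_tb+(u\cdot\nabla)b=\eta\Delta b+(b\cdot\nabla)u+\xi^b, &&\nabla\cdot b=0.
\end{aligned}
\end{equation}
The noise is the projection onto mean-zero, divergence-free fields of a centered Gaussian field with covariance $c_{mm'}\delta_{ij}\delta(t-s)\delta(x-x')$, where $m,m'\in\{u,b\}$ and $(c_{mm'})$ is any non-negative definite matrix. The case $\xi^b=0$, $b\equiv0$ gives the Navier-Stokes equations (NSE).

For the 2-d NSE forced by STWN, Da Prato and Debussche \cite{DD02} obtained global solutions from an explicit Gaussian invariant measure. Hairer and Rosati \cite{HR24} found an energy method which does not need this measure, and Yamazaki adapted it to the 2-d MHD system with $\nu=\eta$ \cite{Y23b} and to the hyperviscous 3-d NSE \cite{Y25}. Hairer and Zhao \cite{HZ24} obtained bounds uniform in time for the 2-d NSE when the noise is weak enough at high frequencies. These energy methods concern solutions which only barely fail to belong to $L^2$.

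For \eqref{mhd} the solution misses $L^2$ by half a derivative. Local well-posedness is due to Zhu and Zhu \cite{ZZ15} for the NSE and to Yamazaki \cite{Y23} for the MHD system. Let $f$ be smooth, radial and compactly supported with $f(0)=1$, and let $\bar y^\epsilon$ be the maximal strong solution forced by $\xi^\epsilon\triangleq f(\epsilon D)\xi$. The main theorem of \cite{Y23} takes $\nu=\eta=1$, noises of equal intensity, and an initial datum in the H\"older-Besov space $\cC^{-z}$, $z\in(\frac12,1)$. It provides a process $\bar y$ with explosion time $\tau>0$ such that, for $\tau_L\triangleq\inf\{t:\nm{\bar y(t)}_{\cC^{-z}}\ge L\}\wedge L$,
\begin{equation}\label{local}
\sup_{t\le\tau_L}\nm{\bar y^\epsilon(t)-\bar y(t)}_{\cC^{-z}}\to0\quad\text{in probability as }\epsilon\to0,\qquad \tau_L\uparrow\tau .
\end{equation}
(A factor $\frac12$ in front of the non-linear terms in \cite{Y23} is removed by rescaling the unknown.) To our knowledge, the strongest global result is that of Hofmanov\'a, Zhu and Zhu \cite{HZZ23}, who used convex integration to construct infinitely many global, probabilistically strong solutions to the NSE. These are not obtained as limits of regularized solutions. In \cite[Section 1.1]{HZZ23} they point out that no global energy estimate is available, and they list the existence of an invariant measure as an open problem. Our purpose is to prove such an estimate and to draw its consequences.

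Let us fix notation. Let $\chi$ be smooth and radial, equal to $1$ on $\{|k|\le\frac12\}$ and supported in $\{|k|\le1\}$. Put $S_r\triangleq\chi(D/r)$ and $S_\infty\triangleq\mathrm{Id}$. For dyadic $\mu\ge1$, let $\Delta_\mu\triangleq S_{2\mu}-S_\mu$ have symbol $\varphi_\mu$, and write $g_\mu\triangleq\Delta_\mu g$ and $\nm g_{\cC^s}\triangleq\sup_\mu\mu^s\nm{g_\mu}_{L^\infty}$. We write $e_k\triangleq e^{ik\cdot x}$, $L^qL^p$ for $L^q_tL^p_x$, and $\cP$ for the Leray projection. Data and solutions are mean-zero and divergence-free.

We use the Els\"asser variables $y=(y^+,y^-)\triangleq(u+b,u-b)$. Let $\varsigma$ exchange the two components, and set
\[
\sD\triangleq d_0+d_1\varsigma,\qquad d_0\triangleq\tfrac{\nu+\eta}2,\qquad d_1\triangleq\tfrac{\nu-\eta}2,\qquad L\triangleq\partial_t-\sD\Delta .
\]
For a tensor $\Psi$ with $3\times3$ blocks $\Psi^{\pm\pm},\Psi^{\pm\mp}$, let $(\Div\Psi)^\pm\triangleq\cP\sum_i\partial_i\Psi^{\mp\pm}_{i\,\cdot}$, and let $B(g,g')\triangleq\Div(g\otimes g')$. Thus $B(g,g')^\pm=\cP(g^\mp\cdot\nabla g'^\pm)$ if $g$ is divergence-free. The regularized system is
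\begin{equation}\label{reg}
Ly+B(y,y)=\xi^\epsilon=\partial_tW^\epsilon,\qquad W^\epsilon\triangleq f(\epsilon D)W.
\end{equation}
Here $W$ is a Wiener process whose mode $k\neq0$ has covariance $\sC\otimes\hat\cP(k)$, with $\sC$ a non-negative definite $2\times2$ matrix.

\begin{definition}
A \emph{Leray solution} of \eqref{reg} is an adapted process $y$, on a filtered space on which $W$ is a Wiener process, with the following properties almost surely. It is weakly continuous in $L^2$, lies in $L^2_{\rm loc}H^1$, and solves \eqref{reg} in distributions. Moreover, $w=y-W^\epsilon$ satisfies
\begin{equation}\label{EI}
\tfrac12\nm{w(t)}_{L^2}^2+\int_s^t\langle\sD\nabla w,\nabla w\rangle\le\tfrac12\nm{w(s)}_{L^2}^2+\int_s^t\langle Lw+B(y,w),w\rangle\qquad\text{for all }t\ge s,
\end{equation}
for $s=0$ and a.e.\ $s>0$. Here $Lw+B(y,w)=\sD\Delta W^\epsilon-B(y,W^\epsilon)$.
\end{definition}

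Since $W^\epsilon$ is smooth in space, such solutions exist for every datum in $L^2$ by the usual Galerkin and compactness argument (see \cite{FG95,SS99}, and \cite{R10} for the pathwise inequality).

\begin{definition}
A \emph{global solution} of \eqref{mhd} is an adapted process $y\in C([0,\infty);H^{-1})$, on a filtered space on which $W$ is a Wiener process, with the following properties almost surely. Every Fourier coefficient of $B(S_ny,S_ny)$ converges in $L^1_{\rm loc}([0,\infty))$ as $n\to\infty$ dyadically. Denoting the limit by $B(y,y)$, we have, mode by mode,
\[
y(t)=y(0)+\int_0^t\big(\sD\Delta y-B(y,y)\big)\,ds+W(t).
\]
A time $t$ is \emph{singular} if $\nm y_{\cC^{-z}}$ is unbounded on every neighborhood of $t$.
\end{definition}

\begin{theorem}\label{main}
Let $\nu,\eta>0$ and $\sC$ be arbitrary, $\frac12<z_0<z<1$, and $y^{\rm in}\in L^2+\cC^{-z_0}$. For $\epsilon\in(0,1]$ let $y^\epsilon$ be any Leray solution of \eqref{reg} starting from $S_{n(\epsilon)}y^{\rm in}$, where $n(\epsilon)\to\infty$ as $\epsilon\to0$.
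\begin{enumerate}
\item For every $p<\infty$,
\begin{equation}\label{bound}
\sup_{\epsilon}\ \sup_{t\ge0}\ \E\Big[\sup_{[t,t+1]}\nm{y^\epsilon}^p_{L^2+\cC^{-z}}+\Big(\int_t^{t+1}\nm{y^\epsilon}^2_{\cC^{-z}}\,ds\Big)^p\Big]<\infty .
\end{equation}
\item The pairs $(y^\epsilon,W)$ are tight in $C([0,\infty);H^{-1}\times H^{-2})$. Every limit point as $\epsilon\to0$ is a global solution of \eqref{mhd} which starts from $y^{\rm in}$ and satisfies \eqref{bound}.
\item Almost surely, the set of singular times of such a limit has locally finite $z$-dimensional Hausdorff measure.
\item Suppose that $y^{\rm in}\in\cC^{-z_0}$ and that \eqref{local} holds, as it does in the settings of \cite{Y23,ZZ15}. If $n(\epsilon)$ grows fast enough, then every limit point coincides with $\bar y$ on $[0,\tau)$.
\item There is a stationary global solution of \eqref{mhd}. It satisfies \eqref{bound} and \textup{(3)} for every $z\in(\frac12,1)$.
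\end{enumerate}
\end{theorem}

\begin{remark}
By (2) and (4), the norm whose explosion defines $\tau$ is locally square integrable up to and beyond $\tau$. For data in $L^2$, and for the stationary solution, $z$ can be arbitrarily close to $\frac12$. This is the regularity threshold of the linear equation, and it is also Leray's bound on the dimension of the singular times without noise. Taking $b^\epsilon\equiv0$ gives the same statements for the NSE.
\end{remark}

\begin{remark}\label{ideas}
Let us explain the two main ideas. Let $X$ solve the linear equation, so that $|X_\mu|\approx\mu^{1/2}$, and let $v$ be the large part of the solution.
\begin{itemize}
\item The usual paracontrolled ansatz removes $v\cdot\nabla X_\mu$ by a corrector of size $|v|\mu^{-1/2}$. This exceeds $X_\mu$ itself where $|v|>\mu$, and it produces super-linear terms in the energy estimate. We instead transport $X_\mu$ by $v$. Seen from any adapted trajectory, STWN is again STWN, so the transported field still has size $\mu^{1/2}$, however large $v$ is. The errors involve only $\nabla v$, and they are linear in it.
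\item In the MHD system the two Els\"asser fields are transported in different directions. This creates a mean stress of size $|b|$, which cannot be absorbed by the dissipation. We show that, by the induction equation, its work is a time derivative up to terms of lower order.
\end{itemize}
Several ingredients come from elsewhere. The removal of sweeping by following a fluid particle appears in physics in \cite{BL87}. Stochastic objects with frozen coefficients are used in \cite{OW19,FG19}, and objects depending on the large part of the solution in \cite{BC24}. The commutator estimate is that of \cite{DL89}, and the Lyapunov function \eqref{lyap} is essentially that of \cite{HZ24}. Lemmas \ref{gauss} and \ref{ref} are variants of the local theory of \cite{ZZ15,Y23}, which we prove in the form that we need.
\end{remark}

\begin{remark}
We do not prove that $\tau=\infty$, nor uniqueness after $\tau$, nor uniqueness of the stationary law. As for trace-class noise, our solutions are probabilistically weak, and a stationary solution takes the place of an invariant measure. In view of the recent constructions of blow-up for the smoothly forced NSE \cite{O26,LR26}, a proof that $\tau=\infty$ could not apply to every smooth forcing.
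\end{remark}

\section{Proof of Theorem \ref{main}: Decomposition of the Solution}

In this section and the next we work on $J\triangleq[0,2]$, and we fix
\[
\alpha\triangleq1-z,\qquad\theta\triangleq\tfrac1{50},\qquad\kappa\triangleq10^{-3}\min\{\alpha,\tfrac12-\alpha\},\qquad\ell=\ell(\mu)\triangleq\mu^{9/10}/32 .
\]
The letters $\mu,\mu',\rho$ are dyadic, and $\mu'\sim\mu$ means $2^{-10}\le\mu'/\mu\le2^{10}$. There are two parameters: a small $\delta>0$, and a damping $\lambda\ge1$ which is large in terms of $\delta$. Implicit constants, and the constants $c,C>0$, do not depend on $\epsilon,\delta,\lambda$, the frequencies or the solution.

\subsection{Stochastic objects}
Let $L_\lambda\triangleq L+\lambda^2$, let $P_t$ be its semigroup, and let $\cI$ be its inverse with zero initial datum. Define
\[
X\triangleq\cI\xi^\epsilon,\qquad Y\triangleq-\cI B(X,X),\qquad T\triangleq-\cI\big(B(X,Y)+B(Y,X)\big),\qquad V\triangleq X+Y .
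\]
Split $B=B_\circ+B_\times$ with $B_\circ(g,g')\triangleq\sum_{\mu'\sim\mu}B(g_{\mu'},g'_\mu)$. For $\bullet\in\{\circ,\times\}$ let $\cN_\bullet g\triangleq B_\bullet(X,g)+B_\bullet(g,X)$. The next lemma is proved in the Appendix.

\begin{lemma}\label{gauss}
There is a random variable $K$, with $\nm K_{L^p(\Omega)}\lesssim_p\lambda^{-c}$ for all $p<\infty$, such that the following hold for all $\mu'\sim\mu$.
\begin{enumerate}
\item We have
\begin{gather*}
\nm{X_\mu}_{L^\infty L^\infty}\le K\mu^{\frac12+\frac\kappa2},\qquad\nm{\Delta_\mu B(X,X)}_{L^{4/\kappa}L^\infty}\le K\mu^{2+\frac\kappa2},\\
\nm{\Delta_\mu(B(X,Y)+B(Y,X))}_{L^2L^\infty}\le K\mu^{\frac32+\kappa}.
\end{gather*}
\item Let $0<|k|,|l|\le(\mu\vee\mu')^\theta$ and $\nm\phi_{L^2(J;\mathbb C^6)}\le1$. If $(F,F')$ is one of $(X,X)$, $(X,Y)$, $(X,T)$, $(Y,Y)$, $(X,\cI\cN_\times(\phi e_k))$, then $\nm{(F_{\mu'}\otimes F'_\mu)^\wedge(l)}_{L^2(J)}\le K\mu^{-1/4}$.
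\item For all $s,s'\in J$ and $h\in\mathbb T^3$,
\[
\big\lVert S_\ell\big(X_{\mu'}(s')\otimes X_\mu(s,\cdot+h)\big)-\E[X_{\mu'}(s',0)\otimes X_\mu(s,h)]\big\rVert_{L^\infty}\le K\mu^{7/8}.
\]
\end{enumerate}
\end{lemma}

\subsection{Paracontrolled ansatz for strong solutions}

\begin{lemma}\label{ref}
There is $c_1>0$ such that the following hold if $K\le\delta^2$.
\begin{enumerate}
\item Let $h$ be smooth with $\nm h_{\cC^{-z}}<\delta$. The strong solution of
\begin{equation}\label{Ueq}
L_\lambda U+B(U,U)=\xi^\epsilon,\qquad U(0)=h,
\end{equation}
exists on $J$, and $\nm{U(t)}_{\cC^{-z}}<\delta$ for $t\in[1,2]$. Moreover, with $Z\triangleq U-V$,
\begin{equation}\label{Ubd}
\nm U_{L^\infty\cC^{-z}}+\nm Z_{L^2L^\infty}\lesssim\delta,\qquad\nm{(U_{\mu'}\otimes U_\mu)^\wedge(l)}_{L^1(J)}\lesssim\mu^{-\kappa},
\end{equation}
whenever $\mu'\sim\mu$ and $0<|l|\le\mu^\theta/4$.
\item Let $[s,s+r]\subset J$, $h\in H^1$, and $\nm h_{\cC^{-z}}+\lambda^2\le c_1r^{-\alpha/2}$. The strong solution of \eqref{reg} which equals $h$ at time $s$ exists on $[s,s+r]$, and its $\cC^{-z}$-norm stays below $r^{-\alpha/2}$ there.
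\end{enumerate}
\end{lemma}

\begin{proof}
To treat both cases, let $U$ be a strong solution of $L_\lambda U+B(U,U)=\xi^\epsilon+\iota\lambda^2U$ on $I=[s,s+r]$, with $U(s)=h$ and $\iota\in\{0,1\}$. Write $\nm g_{q,\gamma}\triangleq\sup_\mu\mu^\gamma\nm{g_\mu}_{L^q(I;L^\infty)}$ and $\sigma\triangleq\frac12+\alpha+\kappa$. Define $Z^\sharp$ and $N$ by
\[
Z\triangleq U-V=T-\cI\cN_\times(1_IZ)+Z^\sharp,\qquad N\triangleq\nm Z_{2,\alpha}+\nm Z_{\infty,-z}+\nm{Z^\sharp}_{1,\sigma}.
\]
Then $\nm Z_{L^2L^\infty}\le\sum_\mu\min\{\mu^{-\alpha},r^{1/2}\mu^z\}N\lesssim r^{\alpha/2}N$. By Lemma \ref{gauss} (1), $\nm{\cN_\times g}_{2,-3/2-\kappa}\lesssim K\nm g_{L^2L^\infty}$. Hence the Schauder estimate \eqref{schauder} gives
\begin{equation}\label{ZZ}
\nm Y_{\infty,-\kappa}\lesssim K,\qquad\nm{Z-Z^\sharp}_{2,\frac12-\kappa}+\nm{Z-Z^\sharp}_{\infty,-\frac12-\kappa}\lesssim K(1+N).
\end{equation}
The remainder has initial value $Z^\sharp(s)=h-V(s)-T(s)$ and solves
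\begin{align*}
-L_\lambda Z^\sharp={}&\big[B(Z,Z)+\cN_\circ Z^\sharp-\iota\lambda^2U\big]+\big[B_\times(Y,Y)+B(Y,Z)+B(Z,Y)\big]\\
&+\big[B_\circ(Y,Y)+\cN_\circ(Z-Z^\sharp)\big].
\end{align*}
By Bony's decomposition, the first bracket has $\nm\cdot_{1,\alpha-1}$-norm at most a multiple of
\[
N_*\triangleq(K+\iota\lambda^2r)(1+N)+r^{\alpha/2}N^2,
\]
and the second has $\nm\cdot_{2,-1-2\kappa}$-norm $\lesssim K(1+N)$.

The third bracket is a sum over $\mu'\sim\mu$ of terms $\Div\Theta$, where $\Theta$ is $Y_{\mu'}\otimes Y_\mu$, or $X_{\mu'}\otimes(Z-Z^\sharp)_\mu$, or the transpose of the latter. By \eqref{ZZ}, $\nm\Theta_{L^2L^\infty}\lesssim K(1+N)\mu^{2\kappa}$. For $\rho\le\mu^\theta/2$ we do better. Inside $\cI\cN_\times$, split $Z=S_{\mu^\theta}Z+(1-S_{\mu^\theta})Z$. The second piece has $L^2L^\infty$-norm $\lesssim\mu^{-\theta\alpha}N$. For the first piece, and for the terms containing $T$ and $Y$, apply Lemma \ref{gauss} (2) to each of the $O(\mu^{6\theta})$ pairs $(k,l)$. This gives
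\begin{equation}\label{Theta}
\nm{\Delta_\rho\Theta}_{L^2L^\infty}\lesssim K(1+N)\big(\mu^{2\kappa-\theta\alpha}+\mu^{6\theta-\frac14}\big)\lesssim K(1+N)\mu^{-\kappa}.
\end{equation}
Summing over $\mu$, the third bracket has $\nm\cdot_{2,-1-2\kappa/\theta}$-norm $\lesssim K(1+N)$. Since $\sigma\le1-2\kappa/\theta$, \eqref{schauder} and \eqref{ZZ} yield
\begin{equation}\label{Nest}
N\lesssim\nm h_{\cC^{-z}}+N_*,\qquad\sup_{t\in I}\nm{U(t)-P_{t-s}h}_{\cC^{-z}}\lesssim N_* .
\end{equation}

The quantity $N$ is continuous in the length of $I$, and it tends to $\nm{Z(s)}_{\cC^{-z}}$ as this length tends to zero. A continuity argument thus gives $N\lesssim\delta$ in case (1), and $N\lesssim c_1r^{-\alpha/2}$ in case (2), as long as $U$ exists. This bounds $U$ in $L^2L^\infty$, so $U$ does not explode. For small $c_1$ we obtain (2). In case (1), \eqref{Nest} gives $\nm{U(t)}_{\cC^{-z}}\le Ce^{-\lambda^2}\delta+C\delta^2<\delta$ for $t\ge1$.

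For the last bound in \eqref{Ubd}, expand $U=X+Y+Z$. Products of $X$ and $Y$ are covered by Lemma \ref{gauss} (2), and products of $X$ and $Z-Z^\sharp$ by \eqref{Theta}. The remaining products $X_{\mu'}\otimes Z^\sharp_\mu$, $Y_{\mu'}\otimes Z_\mu$ and $Z_{\mu'}\otimes Z_\mu$ are $O(\mu^{\kappa-\alpha})$ in $L^1L^\infty$.
\end{proof}

\subsection{Transport in a frozen frame}
This subsection is deterministic. Fix $\mu$ and a divergence-free $v\in L^\infty(J;H^{-1})$, and let $a\triangleq\varsigma S_{\mu/32}v$. A \emph{germ} is a pair of vector fields $G=(G^+,G^-)(t,x_1,x_2)$ whose spectrum in $x_2$ lies in the support of $\varphi_\mu$. Set
\begin{gather*}
\cD G\triangleq\partial_tG+a(t,x_1)\cdot(\nabla_1+\nabla_2)G-\sD\Delta_2G+\lambda^2G,\\
\nm G_{(p)}\triangleq\max_\pm\sup_h\nm{G^\pm(x,x+h)}_{L^p_x},
\end{gather*}
where $a^\pm$ acts on $G^\pm$, and $\Delta_j$ for $j=1,2$ here denotes the Laplacian in $x_j$. Thus the drift is frozen at the base point $x_1$. We call an operator $G\mapsto G'$ \emph{elementary} if
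\[
G'^\pm(x,x+h)=G^{\varpi(\pm)}(\Phi^\pm x,\Phi^\pm x+h+h_0)
\]
for some measure-preserving maps $\Phi^\pm$, a permutation $\varpi$ of the signs, and $h_0\in\mathbb R^3$. Elementary operators preserve $\nm\cdot_{(p)}$.

\begin{lemma}\label{prop}
The propagator of $\cD$ from time $s$ to time $t$ is an integral of elementary operators against a signed measure of total mass $\lesssim e^{-(c\mu^2+\lambda^2)(t-s)}$. In particular, the inverse $\cJ$ of $\cD$ with zero datum satisfies, uniformly in $v$,
\begin{equation}\label{J}
\nm{\cJ F(t)}_{(p)}\lesssim\int_0^te^{-c\mu^2(t-s)}\nm{F(s)}_{(p)}\,ds,\qquad1\le p\le\infty.
\end{equation}
\end{lemma}

\begin{proof}
The propagator $\mathcal T_{t,s}$ of $\partial_t+a\cdot(\nabla_1+\nabla_2)$ is elementary, with $\Phi^\pm$ the backward flows of $a^\pm$. It commutes with scalar multipliers in $x_2$. Treating $d_1\varsigma\Delta_2$ as a perturbation and writing $r=t-s$, the propagator of $\cD$ is
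\[
e^{-\lambda^2r}\sum_{j\ge0}(d_1\Delta_2)^je^{d_0r\Delta_2}\int_{s<t_1<\dots<t_j<t}\mathcal T_{t,t_j}\varsigma\cdots\varsigma\,\mathcal T_{t_1,s}\,dt_1\cdots dt_j .
\]
The simplex has volume $r^j/j!$. Choose $d_2$ with $|d_1|<d_2<d_0$; then $(|d_1|r|k|^2)^j/j!\le(|d_1|/d_2)^je^{d_2r|k|^2}$. Localize the symbol of $(d_1r\Delta)^je^{d_0r\Delta}/j!$ smoothly to $|k|\approx\mu$ and bound four of its derivatives. We find that its kernel has $L^1$-norm
\[
\lesssim(1+j+\mu^2r)^4(|d_1|/d_2)^je^{-c\mu^2r}.
\]
It remains to sum over $j$.
\end{proof}

Let $g(t,x)$ be continuous in time and divergence-free, with $g(0)=0$ and with spectrum in the support of $\varphi_\mu$. Its \emph{lift} is the germ
\begin{equation}\label{lift}
G\triangleq g(x_2)-\cJ\big(a(x_1)\cdot\nabla g(x_2)\big),\qquad\text{which solves}\quad\cD G=(L_\lambda g)(x_2).
\end{equation}
It is divergence-free in $x_2$. Write $S^1_r$ for $S_r$ acting in $x_1$, and $\tr F(x)\triangleq F(x,x)$. Define
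\[
\cR F\triangleq\cP\tr S^1_{\mu/32}F,\qquad[F]\triangleq\nm{S^1_{\mu/8}F}_{L^\infty(J\times\mathbb T^6)}.
\]
For a germ $F$, the field $\cR F$ has spectrum in $\{\mu/4\le|k|\le4\mu\}$, and
\[
\nm{\cR F}_{L^p}\lesssim\nm F_{(p)},\qquad\nm{\cR F}_{L^\infty L^\infty}\lesssim[F].
\]

\begin{lemma}\label{param}
Let $G$ be the lift of $g$. There is a linear map $v'\mapsto\cE[v']$ on divergence-free fields, depending on $v$ and $g$, whose values are divergence-free with spectrum in $\{\mu/4\le|k|\le4\mu\}$, such that
\begin{gather}
L_\lambda\cR G+B(S_{\mu/32}v,\cR G)=L_\lambda g+\cE[v],\label{P1}\\
\nm{\cE[v']}_{L^qL^p}\lesssim[G]\,\nm{\nabla S_{\mu/32}v'}_{L^qL^p},\qquad1\le p,q\le\infty.\label{P2}
\end{gather}
Moreover, for $h\in\mathbb R^3$,
\begin{equation}\label{P3}
\nm{\cR G(t,x+h)-G(t,x,x+h)}_{L^2_{t,x}}\lesssim\mu^{-2}(1+\mu|h|)\,[G]\,\nm{\nabla a}_{L^2L^2}.
\end{equation}
\end{lemma}

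\begin{proof}
Let $\phi$ be the kernel of $S_{\mu/32}$ on $\mathbb R^3$, let $\bar G\triangleq S^1_{\mu/32}G$, and let $a'\triangleq\varsigma S_{\mu/32}v'$. For $\psi\in\{\phi,\partial_j\phi\}$, consider the commutator of $a'\cdot(\nabla_1+\nabla_2)$ with convolution by $\psi$ in $x_1$. Since $a'$ is divergence-free, its action on $G$ is
\[
\Com_\psi[v']\triangleq\int_{\mathbb R^3}\big(a'(x_1)-a'(x_1-e)\big)\cdot\big(\nabla\psi(e)+\psi(e)\nabla_2\big)G(x_1-e,x_2)\,de .
\]
This has $x_1$-spectrum in $\{|k|\le\mu/16\}$, and it is unchanged if $G$ is replaced by $S^1_{\mu/8}G$. Using $\nm{a'-a'(\cdot-e)}_{L^p}\le|e|\nm{\nabla a'}_{L^p}$ and Bernstein's inequality in $x_2$, we get
\begin{equation}\label{com}
\nm{\Com_\phi[v']}_{(p)}+\mu^{-1}\nm{\Com_{\partial_j\phi}[v']}_{(p)}\lesssim[G]\,\nm{\nabla a'}_{L^p}.
\end{equation}
Because $\cD G$ does not depend on $x_1$,
\begin{equation}\label{Gbar}
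\bar G-G=\cJ\Com_\phi[v],\qquad\partial_{1,j}\bar G=\mathcal K_j[v],\quad\text{where }\mathcal K_j[v']\triangleq S^1_{\mu/16}\cJ\Com_{\partial_j\phi}[v'].
\end{equation}
Since $\nabla\tr=\tr(\nabla_1+\nabla_2)$, it follows that
\[
(L_\lambda+a\cdot\nabla)\tr\bar G=L_\lambda g+\tr\Com_\phi[v]-\sD\tr\sum_j(\partial_{1,j}+2\partial_{2,j})\mathcal K_j[v].
\]
Write $\tr\bar G=\cR G+\nabla\pi$, so that $\nm{\nabla\pi}_{L^\infty}\lesssim[G]$. We have $\cP(a\cdot\nabla\nabla\pi)=-\cP\sum_j\partial_j\pi\nabla a_j$. Hence \eqref{P1} holds with
\[
\cE[v']\triangleq\cP\Big(\tr\Com_\phi[v']-\sD\tr\sum_j(\partial_{1,j}+2\partial_{2,j})\mathcal K_j[v']+\sum_j\partial_j\pi\nabla a'_j\Big).
\]
The bound \eqref{P2} follows from \eqref{com}, \eqref{J} and Bernstein's inequality.

The difference in \eqref{P3} equals
\[
-\nabla\pi(x+h)+\int_0^1h\cdot\nabla_1\bar G(x+rh,x+h)\,dr+(\bar G-G)(x,x+h).
\]
Here $\Delta\pi=\tr(\nabla_1\cdot\bar G)$, because $\nabla_2\cdot\bar G=0$. So all three terms are bounded by \eqref{Gbar}, \eqref{com} and \eqref{J}.
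\end{proof}

\subsection{The transported ansatz}
Define
\begin{equation}\label{lyap}
\fd(g)\triangleq\inf\{\nm{g-h}_{L^2}:\ h\text{ smooth},\ \nm h_{\cC^{-z}}<\delta\}.
\end{equation}
Let $y$ be a Leray solution of \eqref{reg}, whose datum may be random. From a countable dense family, choose an $\mathcal F_0$-measurable $h$ as in \eqref{lyap} with $\nm{y(0)-h}_{L^2}\le\fd(y(0))+1$. Let $U$ solve \eqref{Ueq}. Put $v\triangleq y-U$ until $U$ explodes or $\nm U_{\cC^{-z}}$ reaches $1$, and $v\triangleq0$ afterwards. Then $v$ is adapted, and $v=y-U$ on all of $J$ if $K\le\delta^2$.

We apply the previous subsection with this $v$ at every frequency, marking the frequency by a superscript. Let $G^\mu$ be the lift of $V_\mu$. The essential feature of the next bound is that it does not depend on the size of $v$.

\begin{lemma}\label{galileo}
The random variable $K'\triangleq\sup_\mu\mu^{-\frac12-\kappa}[G^\mu]$ satisfies $\nm{K'}_{L^p(\Omega)}\lesssim_p\lambda^{-c}$ for all $p<\infty$.
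\end{lemma}

\begin{proof}
Let $G_0$ solve $(\cD+d_1\varsigma\Delta_2)G_0=\xi^\epsilon_\mu(x_2)$ with zero datum; its two components are decoupled. Fix a sign and $x\in\mathbb T^3$. The trajectory $\gamma$ of $a^\pm$ starting from $x$ is adapted. The process $g_x(t,h)\triangleq G_0^\pm(t,\gamma_t,\gamma_t+h)$ solves
\[
dg_x=(d_0\Delta-\lambda^2)g_x\,dt+\sum_k\varphi_\mu(k)f(\epsilon k)e_k(h)\,e^{ik\cdot\gamma_t}d\hat W^\pm_k .
\]
By L\'evy's characterization, the family $\int e^{ik\cdot\gamma}d\hat W^\pm_k$ has the same law as the family $\hat W^\pm_k$. Hence $g_x$ has the law of $X^\pm_\mu$ for the diffusivities $\nu=\eta=d_0$. The flow preserves Lebesgue measure, so Lemma \ref{gauss} (1) gives
\[
\E\sup_t\nm{G_0(t)}_{(p)}^p\le\sum_\pm\int_{\mathbb T^3}\E\sup_{t,h}|g_x(t,h)|^p\,dx\lesssim\big(\lambda^{-c}\mu^{\frac12+\frac\kappa2}\big)^p .
\]
Now $G^\mu=G_0+\cJ\big(d_1\varsigma\Delta_2G_0-B(X,X)_\mu(x_2)\big)$. By \eqref{J} and Lemma \ref{gauss} (1), $G^\mu$ obeys the same bound. Bernstein's inequality on $\mathbb T^6$ gives $[G^\mu]\lesssim\mu^{6/p}\sup_t\nm{G^\mu}_{(p)}$. Take $p\ge24/\kappa$ and sum over $\mu$.
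\end{proof}

From now until Proposition \ref{step} we argue pathwise on the event
\begin{equation}\label{event}
\Omega_\lambda\triangleq\{K+K'\le\delta^2\},\qquad\mathbb P(\Omega_\lambda^c)\lesssim_{\delta,p}\lambda^{-p}\quad\text{for all }p.
\end{equation}
Our first corrector is
\[
Q\triangleq\sum_\mu Q^\mu,\qquad Q^\mu\triangleq\tilde V^\mu-V_\mu,\qquad\tilde V^\mu\triangleq\cR^\mu G^\mu.
\]
Let $M\triangleq\nm v_{L^\infty L^2}+\nm v_{L^2H^{2/5}}$. By Lemma \ref{galileo}, \eqref{lift} and \eqref{J},
\begin{equation}\label{Q}
\nm{\tilde V^\mu}_{L^\infty L^\infty}+\nm{V_\mu}_{L^\infty L^\infty}\lesssim\delta\mu^{\frac12+\kappa},\qquad\nm{Q^\mu}_{L^\infty L^2}\lesssim\delta M\mu^{-\frac12+\kappa}.
\end{equation}
Summing \eqref{P1} over $\mu$ gives
\begin{equation}\label{Qeq}
L_\lambda Q+B(v,V+Q)=\Pi[v],\qquad\Pi[g]\triangleq\sum_\mu\Big(\cE^\mu[g]+B\big((1-S_{\mu/32})g,\cR^\mu G^\mu\big)\Big).
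\end{equation}
By \eqref{P2}, for $0\le\gamma\le1$,
\begin{equation}\label{Pi}
\nm{\Pi[g]}_{L^2H^{-1}}\lesssim\sum_\mu\mu^{-\gamma}[G^\mu]\,\nm g_{L^2H^\gamma}.
\end{equation}
The sum converges for $\gamma>\frac12+\kappa$. The field $Q$ just misses this regularity, so we need a second corrector. Write
\[
\Pi[Q]+B(V,Q)=\sum_\mu\cE^\mu[Q]+\sum_{\mu',\mu}F^{\mu',\mu},\qquad F^{\mu',\mu}\triangleq B\big((1-S_{\mu/32})Q^{\mu'},\tilde V^\mu\big)+B(V_{\mu'},Q^\mu).
\]
We split this as $F^{\rm lo}+F^{\rm hi}$, where
\begin{equation}\label{Flo}
F^{\rm lo}\triangleq\sum_{\mu'\sim\mu}S_\ell F^{\mu',\mu}=\sum_{\mu'\sim\mu}\Div S_\ell\big(\tilde V^{\mu'}\otimes\tilde V^\mu-V_{\mu'}\otimes V_\mu\big).
\end{equation}
The second equality holds because $S_\ell B(S_{\mu/32}Q^{\mu'},\tilde V^\mu)=0$. We claim that
\begin{equation}\label{Fhi}
\nm{F^{\rm hi}_\rho}_{L^\infty L^\infty}\lesssim\delta\rho^{9/4},\qquad\nm{F^{\rm hi}_\rho}_{L^\infty L^2}\lesssim\delta M\rho^{8/7}.
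\end{equation}
Indeed, by \eqref{Q} we have $\nm{Q^\mu}_{L^\infty L^p}\lesssim M_p\mu^{\gamma_p}$ for $p\in\{2,\infty\}$, where $(M_\infty,\gamma_\infty)=(1,\frac12+\kappa)$ and $(M_2,\gamma_2)=(M,-\frac12+\kappa)$. In both cases $\gamma_p>-1$.
\begin{itemize}
\item The term $\cE^\mu[Q]$ has frequency comparable to $\mu$. For $\mu'\not\sim\mu$, the term $F^{\mu',\mu}$ has frequency comparable to $\mu\vee\mu'$, and the derivative in it falls on the factor of frequency $\mu$. By \eqref{P2} and \eqref{Q}, these terms contribute $\lesssim\delta M_p\rho^{\frac32+\kappa+\gamma_p}$ to block $\rho$.
\item For $\mu'\sim\mu$, block $\rho$ of $(1-S_\ell)F^{\mu',\mu}$ has norm $\lesssim\delta M_p\,\rho\,\mu^{\frac12+\kappa+\gamma_p}$, and it vanishes unless $\rho\lesssim\mu\lesssim\rho^{10/9}$.
\end{itemize}
Summation gives \eqref{Fhi}.

Let $G_R^\rho\triangleq-\cJ^\rho\big(F^{\rm hi}_\rho(x_2)\big)$, which is the lift of $-\cI F^{\rm hi}_\rho$. Our second corrector is $R\triangleq\sum_\rho\cR^\rho G^\rho_R$. By \eqref{J}, \eqref{Fhi} and \eqref{P1},
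\begin{equation}\label{R}
[G^\rho_R]\lesssim\delta\rho^{1/4},\qquad\nm R_{L^\infty H^{4/5}}\lesssim\delta M,\qquad L_\lambda R+B(v,R)=-F^{\rm hi}+\Pi_R[v].
\end{equation}
Here $\Pi_R$ is defined as in \eqref{Qeq}, and satisfies \eqref{Pi}, with $G_R$ in place of $G$.

Our ansatz is
\[
y=U+Q+R+w,\qquad A\triangleq\nm w_{L^\infty L^2}+\nm w_{L^2H^1}.
\]
As $\epsilon>0$, both $Q$ and $R$ are trigonometric polynomials which are Lipschitz in time and vanish at $t=0$. Hence $A<\infty$ and $w(0)=y(0)-h$. Also $w$ satisfies \eqref{EI}; see Section \ref{prelim}. From \eqref{Q} and \eqref{R} we get $M\lesssim A+\delta M$. For small $\delta$, therefore,
\begin{equation}\label{sizes}
M\lesssim A,\qquad\nm Q_{L^\infty H^{2/5}}+\nm R_{L^\infty H^{4/5}}\lesssim\delta A,\qquad\nm{(V,Q,R)}_{L^\infty\cC^{-1/2-\kappa}}\lesssim\delta .
\end{equation}
Finally, subtract \eqref{Qeq} and \eqref{R} from $Lv+B(y,v)+B(v,U)=\lambda^2U$, and recall that $U=V+Z$. We find
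\begin{equation}\label{weq}
\begin{aligned}
Lw+B(y,w)+F^{\rm lo}={}&\lambda^2(U+Q+R)-\Pi[w+R]-\Pi_R[v]\\
&-B(v,Z)-B(Z,Q+R)-B(V,R).
\end{aligned}
\end{equation}
The right side has $L^2H^{-1}$-norm $\lesssim\delta(A+\lambda^2)$. For $\Pi$ and $\Pi_R$ this follows from \eqref{Pi} with $\gamma=\frac45$ and $\gamma=\frac25$, respectively. For the other terms it follows from \eqref{Ubd}, \eqref{sizes} and the product estimate \eqref{product}.

\section{Proof of Theorem \ref{main}: Energy Estimate}

\subsection{The resonant term}
It remains to understand $F^{\rm lo}$. For $k$ in the support of $\varphi_\mu$, let the $2\times2$ matrix $\sE^\mu_k(t,s,x)$ solve
\begin{equation}\label{Ek}
\big(\partial_t+a^\mu\cdot(\nabla+ik)+|k|^2\sD+\lambda^2\big)\sE^\mu_k=0,\qquad\sE^\mu_k(s,s,x)=\mathrm{Id},
\end{equation}
where $a^{\mu,\pm}$ acts on row $\pm$. Let $\sE^0_k$ be the solution for zero drift. Apply Lemma \ref{prop} to germs of the forms $\sF(x_1)e_k(x_2)$ and $\sF(x_1)e_k(x_2-x_1)$. It shows that the propagator of \eqref{Ek}, with or without the term $ia^\mu\cdot k$, has norm $\lesssim e^{-(c\mu^2+\lambda^2)(t-s)}$ on every $L^p$.

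For $\mu'\sim\mu$ and $1\le n\le\infty$, let $\zeta(k)\triangleq f(\epsilon k)^2\chi(k/n)^2\varphi_{\mu'}(k)\varphi_\mu(k)$. We define the \emph{mean stress}
\begin{equation}\label{Psi}
\Psi_n^{\mu',\mu}(t,x)\triangleq\sum_k\zeta(k)\int_0^t\big[\sE^{\mu'}_k\sC(\sE^\mu_k)^*-\sE^0_k\sC\sE^0_k\big](t,s,x)\,ds\otimes\hat\cP(k).
\end{equation}
Since $\sE^\mu_{-k}=\overline{\sE^\mu_k}$, the bracket may be replaced by its real part. Finite values of $n$ are needed only for the passage to the limit.

\begin{lemma}\label{res}
For $\mu'\sim\mu$ and $1\le n\le\infty$,
\begin{gather}
\big\lVert S_\ell\big(S_n\tilde V^{\mu'}\otimes S_n\tilde V^\mu-S_nV_{\mu'}\otimes S_nV_\mu\big)-\Psi^{\mu',\mu}_n\big\rVert_{L^2L^2}\lesssim\delta A\mu^{-1/20},\label{res1}\\
\nm{\Psi^{\mu',\mu}_n}_{L^2L^2}\lesssim\min\{\mu,\ A^{6/5}\mu^{-1/5}\}.\label{res2}
\end{gather}
\end{lemma}

\begin{proof}
We may assume $n\ge\mu/4$, since otherwise all terms vanish. Then $S_n$ is convolution with a measure of bounded mass and of first moment $O(\mu^{-1})$.

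Write $\nabla V_\mu$ as the convolution of $V_\mu$ with a kernel of mass $O(\mu)$. By \eqref{lift} and Lemma \ref{prop},
\begin{equation}\label{shifts}
G^\mu(t,x,\cdot)=V_\mu(t)+\int\mathfrak m^\mu_{t,x}(ds,dh)\,V_\mu(s,\cdot+h).
\end{equation}
The matrix-valued measure $\mathfrak m^\mu_{t,x}$ is determined by the drift $a^\mu$. Its total variation is at most $m^\mu(t,x)$, where $\nm{m^\mu}_{L^\infty L^2}\lesssim\mu^{-1}\nm{a^\mu}_{L^\infty L^2}$, because the maps $\Phi^\pm$ preserve measure. Thus $m\triangleq m^\mu+m^{\mu'}$ satisfies $\nm m_{L^2L^2}\lesssim A/\mu$. We estimate the function in \eqref{res1} separately on two sets of points $(t,x)$.

\emph{The set $\{m>\mu^{1/16}\}$.} For $\lambda$ large in terms of $\delta$,
\[
|\Psi^{\mu',\mu}_n|\lesssim\frac{\mu^3}{\mu^2+\lambda^2}\le\min\{\mu,\ \delta\mu^{1+2\kappa}\}.
\]
Together with \eqref{Q}, this bounds the function in \eqref{res1} by $C\delta\mu^{1+2\kappa}\le C\delta\mu^{\frac{15}{16}+2\kappa}m$, which suffices.

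\emph{The set $\{m\le\mu^{1/16}\}$.} Write $S_\ell$ and $S_n$ as convolutions. In the first product, replace $\tilde V^{\mu'}(t,x+h)$ by $G^{\mu'}(t,x,x+h)$, and then do the same for $\tilde V^\mu$. On the present set, \eqref{shifts} gives $|G^{\mu'}(t,x,\cdot)|\lesssim\delta\mu^{\frac12+\kappa+\frac1{16}}$. The kernel of $S_\ell$ has first moment $O(\mu^{-9/10})$, and $\nm{\nabla a^\mu}_{L^2L^2}\lesssim\mu^{3/5}A$. By \eqref{P3}, the replacement costs in $L^2L^2$ at most a multiple of
\[
\delta\mu^{\frac12+\kappa+\frac1{16}}\cdot\mu^{-2+\frac1{10}}\cdot\mu^{\frac12+\kappa}\cdot\mu^{\frac35}A\le\delta A\mu^{-1/5}.
\]
By \eqref{shifts}, the resulting difference of products is an integral of
\[
S_\ell\big(V_{\mu'}(s',\cdot+h')\otimes V_\mu(s,\cdot+h)\big)(x)
\]
against a measure in $(s',h',s,h)$ of total variation $\lesssim m+m^2\lesssim\mu^{1/16}m$. By Lemma \ref{gauss} (3) and $|Y_\mu|\lesssim\delta\mu^\kappa$, this integrand differs by $O(\delta\mu^{7/8})$ from the deterministic function $\E[X_{\mu'}(s',h')\otimes X_\mu(s,h)]$. The resulting error is $O(\delta\mu^{15/16}m)$, which suffices.

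The integral of this deterministic function depends only on the drifts, so we may compute it as if the drifts were deterministic. It is then the expected tensor product of the lifts of $S_nX_{\mu'}$ and $S_nX_\mu$, minus $\E[S_nX_{\mu'}\otimes S_nX_\mu]$. For a deterministic drift, the lift of $X_\mu$ is
\[
\sum_k\varphi_\mu(k)f(\epsilon k)e_k(x_2)\int_0^t\sE_k^\mu(t,s,x_1)\,d\hat W_k(s).
\]
By It\^o's isometry the integral is therefore exactly \eqref{Psi}. This proves \eqref{res1}.

It remains to prove the second bound in \eqref{res2}. Drop the superscript $\mu$ and put $\sF\triangleq\sE_k-\sE^0_k$. The operator $\partial_t+a\cdot\nabla+|k|^2\sD+\lambda^2$ maps $\sF$ to $-i(a\cdot k)\sE_k$, and it maps $\re\sF$ to $(a\cdot k)\operatorname{Im}\sF$. The first identity gives
\[
\nm\sF_{L^p}\lesssim e^{-c\mu^2(t-s)}\mu\int_s^t\nm a_{L^p}.
\]
Interpolating the case $p=2$ with $\nm\sF_{L^\infty}\lesssim e^{-c\mu^2(t-s)}$, we get $\nm\sF_{L^{10}}\lesssim e^{-c\mu^2(t-s)}(A/\mu)^{1/5}$. The second identity and H\"older's inequality now give
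\[
\nm{\re\sF}_{L^2}+\nm{|\sF|^2}_{L^2}\lesssim e^{-c\mu^2(t-s)}(A/\mu)^{1/5}\,\mu\int_s^t\nm v_{L^{5/2}} .
\]
The same holds at frequency $\mu'$. Hence the right side also bounds the $L^2$-norm of the real part of the bracket in \eqref{Psi}. Summing over $O(\mu^3)$ modes and integrating in $s$,
\[
\nm{\Psi^{\mu',\mu}_n(t)}_{L^2}\lesssim(A/\mu)^{1/5}\int_0^t\mu^2e^{-c\mu^2(t-r)}\nm{v(r)}_{L^{5/2}}\,dr.
\]
We conclude by Young's inequality and the embedding $H^{2/5}\subset L^{5/2}$.
\end{proof}

Let $\Psi\triangleq\sum_{\mu'\sim\mu}\Psi_\infty^{\mu',\mu}$. By \eqref{Flo}, \eqref{weq} and Lemma \ref{res},
\begin{equation}\label{weq2}
Lw+B(y,w)=E-\Div\Psi,\qquad\nm E_{L^2H^{-1}}\lesssim\delta(A+\lambda^2),\qquad\nm\Psi_{L^2L^2}\lesssim A.
\end{equation}

\subsection{The work of the mean stress}
The bound on $\Psi$ in \eqref{weq2} contains no small factor. This is the second difficulty described in Remark \ref{ideas}.

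\begin{lemma}\label{work}
For $0\le s\le t\le2$ we have $\big|\int_s^t\langle\Div\Psi,w\rangle\big|\le\delta A^2+C_\delta\lambda^4$.
\end{lemma}

\begin{proof}
By \eqref{weq2} we may assume $A\ge\lambda^2$. Let $\Xi\ge1$. By \eqref{res2}, the terms with $\mu\notin[A/\Xi,\Xi A]$ contribute at most $C\Xi^{-1/5}A^2$. We fix $\Xi$ so that this is at most $\delta A^2/2$. By Young's inequality, it suffices to show that each of the $O_\Xi(1)$ remaining terms contributes $O_\Xi(A^{19/10})$. Fix such a pair $\mu'\sim\mu$; constants may now depend on $\Xi$.

By \eqref{Ubd}, \eqref{sizes} and \eqref{product}, $\nm{B(y-w,w)}_{L^2H^{-1}}\lesssim\delta A$. Hence
\begin{equation}\label{weq3}
\nm{Lw+B(w,w)}_{L^2H^{-1}}\lesssim A.
\end{equation}
Write $w^\pm=\omega\pm\beta$, so that $\omega$ and $\beta$ are the velocity part and the magnetic part of $w$.

\emph{Step 1: the stress is nearly a function of $\beta$.} For a constant drift $a$, let
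\[
\sM_k(a)\triangleq|k|^2\sD+\lambda^2+i\operatorname{diag}(k\cdot a^+,k\cdot a^-).
\]
Its Hermitian part is at least $c\mu^2$, so Duhamel's formula gives
\begin{equation}\label{expM}
|\nabla_a^je^{-r\sM_k(a)}|\lesssim_j\mu^{-j}e^{-c\mu^2r},\qquad r\ge0,\ j\ge0.
\end{equation}
Let $N\triangleq A^{1/4}$ and $\tilde a\triangleq\varsigma S_Nw$. By \eqref{sizes} and \eqref{weq3},
\begin{gather*}
\nm{a^\mu-\tilde a}_{L^2L^2}\le\nm{(S_{\mu/32}-S_N)v}_{L^2L^2}+\nm{S_N(Q+R)}_{L^2L^2}\lesssim N^{-2/5}A+N,\\
\nm{\partial_t\tilde a}_{L^2L^2}+A\nm{\nabla\tilde a}_{L^\infty L^\infty}\lesssim N^{5/2}A^2 .
\end{gather*}
Insert $\exp(-(t-s)\sM_k(\tilde a(t,x)))$ into \eqref{Ek}. By \eqref{expM}, the residual has $L^2$-norm $\lesssim\mu e^{-c\mu^2(t-s)}g(t)$, where
\[
g\triangleq\nm{a^\mu-\tilde a}_{L^2}+\mu^{-2}\big(\nm{\partial_t\tilde a}_{L^2}+\nm{a^\mu}_{L^2}\nm{\nabla\tilde a}_{L^\infty}\big),\qquad\nm g_{L^2(J)}\lesssim A^{9/10}.
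\]
So this matrix differs from $\sE^\mu_k$ by $O\big(e^{-c\mu^2(t-s)}\mu\int_s^tg\big)$ in $L^2$. The same argument applies to $\sE^{\mu'}_k$. Summing as at the end of the previous proof, we see that replacing both matrices by this exponential changes $\Psi^{\mu',\mu}_\infty$ by $O(A^{9/10})$ in $L^2L^2$.

We make three further replacements, with errors measured in $L^2L^2$.
\begin{itemize}
\item We replace $\tilde a$ by $\varsigma w$. By \eqref{expM} the error is $O(\nm{w-S_Nw}_{L^2L^2})=O(A/N)$. After this, $\omega$ enters only through a scalar phase, which cancels in \eqref{Psi}.
\item We extend the integral over $r=t-s$ to $(0,\infty)$. The error is $O(\nm{\mu e^{-c\mu^2t}}_{L^2_t})=O(1)$.
\item We replace the sum over $k$ by an integral. The summand has $k$-gradient $O(\mu^{-3}(1+|\beta|/\mu))$, so the error is $O(1)$.
\end{itemize}
The bracket in \eqref{Psi} has now become Hermitian, so its two off-diagonal entries have the same real part. Thus the two off-diagonal blocks of $\Psi_\infty^{\mu',\mu}$ both equal $\Psi_0(\beta(t,x))$, up to $O(A^{9/10})$ in $L^2L^2$, where
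\[
\Psi_0(\beta)\triangleq\int_{\mathbb R^3}\zeta(k)\hat\cP(k)\int_0^\infty\re\Big[e^{-r\sM_k(a)}\sC e^{-r\sM_k(a)^*}\Big]_{+-}\Big|^{a=(-\beta,\beta)}_{a=0}\,dr\,dk .
\]
It remains to bound $\int_s^t\int\Psi_0(\beta):\nabla\omega$.

\emph{Step 2: the induction equation.} The symmetric matrix $\Psi_0(\beta)$ is smooth in $\beta\in\mathbb R^3$ and vanishes at $0$. By \eqref{expM}, $|\nabla^j\Psi_0|\lesssim\mu^{1-j}$. Since $\zeta$ is radial, $\Psi_0(O\beta)=O\Psi_0(\beta)O^T$ for every orthogonal matrix $O$. Hence
\[
\Psi_0(\beta)=\psi_1(|\beta|)\,\mathrm{Id}+\psi(|\beta|)\frac{\beta\otimes\beta}{|\beta|^2},\qquad\psi(r)\triangleq\Psi_0(r,0,0)_{11}-\Psi_0(r,0,0)_{22}.
\]
The function $\psi$ is smooth and even, with $\psi(0)=0$, $|\psi'|\lesssim1$ and $|\psi''|\lesssim\mu^{-1}$. Therefore $\mathcal G(\beta)\triangleq\int_0^{|\beta|}\psi(r)r^{-1}dr$ is smooth, with $|\nabla\mathcal G|\lesssim1$ and $|\nabla^2\mathcal G|\lesssim\mu^{-1}$. As $\nabla\cdot\omega=0$,
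\[
\Psi_0(\beta):\nabla\omega=\nabla\mathcal G(\beta)\cdot(\beta\cdot\nabla\omega).
\]
The field $\omega\cdot\nabla\beta-\beta\cdot\nabla\omega$ is divergence-free. So the magnetic component of \eqref{weq3} contains no pressure, and it reads
\[
\beta\cdot\nabla\omega=\partial_t\beta+\omega\cdot\nabla\beta-\eta\Delta\beta+E',\qquad\nm{E'}_{L^2H^{-1}}\lesssim A,
\]
with $E'$ of mean zero. We test this equation with $\nabla\mathcal G(\beta)$. This is justified by mollifying in space, because $\nabla\mathcal G(\beta)\in L^\infty L^\infty\cap L^2H^1$ while $\partial_t\beta\in L^1L^1+L^2H^{-1}$. The transport term vanishes, and we obtain
\[
\Big|\int_s^t\!\!\int\Psi_0(\beta):\nabla\omega\Big|\lesssim\nm{\mathcal G(\beta)}_{L^\infty L^1}+\mu^{-1}\nm{\nabla\beta}_{L^2L^2}\big(\nm{\nabla\beta}_{L^2L^2}+\nm{E'}_{L^2H^{-1}}\big)\lesssim A .\qedhere
\]
\end{proof}

\subsection{The estimate on one time interval}
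For $l\neq0$ and dyadic $n$, let
\[
\fb_{n,l}(g,g')\triangleq(g\otimes g'-S_ng\otimes S_ng')^\wedge(l).
\]

\begin{proposition}\label{step}
There are $\delta>0$, $q\in(0,1)$ and $C<\infty$ with the following property. For every $\epsilon$ and every Leray solution $y$ of \eqref{reg}, there is a random variable $\Lambda\ge1$, all of whose moments are bounded independently of $\epsilon$ and $y$, such that almost surely, with $d\triangleq\fd(y(0))$:
\begin{enumerate}
\item $\fd(y(t))\le qd+C\Lambda^2$ for $t\in[1,2]$;
\item $\sup_J\nm y_{L^2+\cC^{-z}}+\nm y_{L^2(J;\cC^{-z})}\le C(d+\Lambda^2)$;
\item $\nm{\fb_{n,l}(y,y)}_{L^1(J)}\le C(d+\Lambda^2)^2n^{-\kappa}$ for all $l\ne0$ and all dyadic $n\ge n_0(l)$;
\item for a.e.\ $s\in J$ and all $r\in(0,2-s]$, the inequality $\nm{y(s)}_{\cC^{-z}}+\Lambda^2\le c_1r^{-\alpha/2}$ implies $\sup_{[s,s+r]}\nm y_{\cC^{-z}}\le r^{-\alpha/2}$.
\end{enumerate}
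\end{proposition}

\begin{proof}
We prove (1)--(4) on $\Omega_\lambda$, with $\lambda$ in place of $\Lambda$, for all $\lambda\ge\lambda_0(\delta)$. We then let $\Lambda$ be the least dyadic $\lambda\ge\lambda_0$ for which $\Omega_\lambda$ occurs; its moments are bounded by \eqref{event}.

Let $e(t)\triangleq\nm{w(t)}^2_{L^2}$ and $c_0\triangleq2\min\{\nu,\eta\}$. By \eqref{EI}, \eqref{weq2} and Lemma \ref{work}, for $s=0$ and a.e.\ $s>0$, and for all $t\in[s,2]$,
\begin{equation}\label{energy}
e(t)+c_0\int_s^t\nm{\nabla w}_{L^2}^2\le e(s)+e_*,\qquad e_*\triangleq C\delta A^2+C_\delta\lambda^4 .
\end{equation}
For small $\delta$, the case $s=0$ gives
\[
A\le C\nm{w(0)}_{L^2}+C_\delta\lambda^2,\qquad\text{where }\nm{w(0)}_{L^2}\le d+1.
\]
This implies (2), by \eqref{Ubd}, \eqref{sizes} and the embedding $H^1\subset\cC^{-1/2}$.

Next, \eqref{energy} gives $e(s)\ge e(t)-e_*$ for a.e.\ $s<t$. Insert this into the case $s=0$ and use Poincar\'e's inequality, to get $(1+c_0t)(e(t)-e_*)\le e(0)$. For $t\ge1$ the field $U(t)$ is a competitor in \eqref{lyap}, by Lemma \ref{ref} (1). Therefore
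\[
\fd(y(t))\le\nm{w(t)}_{L^2}+C\delta A\le\big((1+c_0)^{-1/2}+C\delta^{1/2}\big)(d+1)+C_\delta\lambda^2 .
\]
We now fix $\delta$ small enough to obtain (1).

For $n$ large in terms of $l$, we have $\fb_{n,l}(g,g')=\sum(g_{\mu'}\otimes g'_\mu)^\wedge(l)$, where the sum runs over $\mu'\sim\mu$ with $\mu\vee\mu'\ge n$. So $\fb_{n,l}(U,U)=O(n^{-\kappa})$ in $L^1(J)$, by \eqref{Ubd}. Next,
\[
\fb_{n,l}(V+Q,V+Q)-\fb_{n,l}(V,V)=\sum_{\mu'\sim\mu\gtrsim n}\big(\fb_{n,l}(\tilde V^{\mu'},\tilde V^\mu)-\fb_{n,l}(V_{\mu'},V_\mu)\big).
\]
By Lemma \ref{res}, used with $n$ and with $\infty$, this is $O(An^{-1/20}+A^{6/5}n^{-1/5})$. The other terms of $\fb_{n,l}(y,y)$ are of two kinds. They either pair $Q\in L^\infty H^{2/5}$ with $Z\in L^2L^2$, or pair $R+w\in L^2H^{4/5}$ with a field of norm $O(1+A)$ in $L^2H^{-3/5}$. They are $O((1+A)^2n^{-1/5})$, and (3) follows.

Finally, for a.e.\ $s$ we have $y(s)\in H^1$ and \eqref{EI} holds from time $s$. So (4) follows from Lemma \ref{ref} (2) and weak-strong uniqueness.
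\end{proof}

\section{Conclusion of the proof of Theorem \ref{main}}

\emph{Proof of (1).} Write $y^{\rm in}=g+g'$ with $g\in L^2$ and $g'\in\cC^{-z_0}$. If $N$ is large, then $h=S_{n(\epsilon)}(1-S_N)g'$ satisfies $\nm h_{\cC^{-z}}<\delta$ for all $\epsilon$. Hence $\sup_\epsilon\fd(y^\epsilon(0))<\infty$.

By Fubini's theorem there are deterministic times $0=s_0<s_1<\cdots$, with $1\le s_{j+1}-s_j\le2$, from which \eqref{EI} holds almost surely. Apply Proposition \ref{step} on each interval $[s_j,s_j+2]$. Its part (1) gives
\[
\nm{\fd(y^\epsilon(s_{j+1}))}_{L^p(\Omega)}\le q\nm{\fd(y^\epsilon(s_j))}_{L^p(\Omega)}+C_p ,
\]
so these norms are bounded uniformly in $j$ and $\epsilon$. Its part (2) then gives \eqref{bound}. Its part (3) gives
\begin{equation}\label{tail}
\sup_\epsilon\sup_{t\ge0}\E\nm{\fb_{n,l}(y^\epsilon,y^\epsilon)}_{L^1(t,t+1)}\lesssim n^{-\kappa},\qquad n\ge n_0(l).
\end{equation}

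\emph{Proof of (2).} For $0\le s\le t\le t_0$ and $n\ge n_0(l)$, equation \eqref{reg} shows that $|\hat y^\epsilon_l(t)-\hat y^\epsilon_l(s)|$ is at most
\[
C_{l,n}(t-s)\Big(1+\sup_{[0,t_0]}\nm{y^\epsilon}_{H^{-1}}^2\Big)+C|l|\,\nm{\fb_{n,l}(y^\epsilon,y^\epsilon)}_{L^1(0,t_0)}+C|\hat W_l(t)-\hat W_l(s)| .
\]
By \eqref{bound} and \eqref{tail}, each mode is therefore tight in $C([0,t_0])$. Since $L^2+\cC^{-z}$ embeds compactly in $H^{-1}$, tightness follows.

Let $(y,W)$ be a limit point. The increments of $W$ after time $t$ remain independent of $(y,W)|_{[0,t]}$, so $W$ is a Wiener process for the filtration generated by the pair. The bound \eqref{bound} passes to the limit by lower semicontinuity.

The quantity $(S_{2n}y\otimes S_{2n}y-S_ny\otimes S_ny)^\wedge(l)$ is a continuous function of finitely many modes. By \eqref{tail} and Fatou's lemma, its $L^1(0,t_0)$-norm has expectation $O(n^{-\kappa})$. This is summable over dyadic $n$, so $B(y,y)$ exists almost surely. In the same way, $y$ solves mode $l$ of the equation with $B(S_ny,S_ny)$ in place of $B(y,y)$, up to an error whose supremum over $[0,t_0]$ has expectation $O(n^{-\kappa})$. Letting $n\to\infty$ shows that $y$ is a global solution.

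\emph{Proof of (3).} For small $r>0$ let $I_j\triangleq[jr/2,(j+1)r/2]$. Call $I_j$ \emph{bad} for a path $y$ if $\sup_{I_j}\nm y_{\cC^{-z}}>r^{-\alpha/2}$. Consider one of the intervals $[s_i,s_i+2]$. Outside an event of probability $O(r)$, its variable $\Lambda$ satisfies $2\Lambda^2\le c_1r^{-\alpha/2}$. In that case, suppose that $I_{j-1}\cup I_j\subset[s_i,s_i+2]$ and that $I_j$ is bad for $y^\epsilon$. Proposition \ref{step} (4) then forces $\nm{y^\epsilon}_{\cC^{-z}}\ge\frac12c_1r^{-\alpha/2}$ a.e.\ on $I_{j-1}$, so that
\[
\int_{I_{j-1}}\nm{y^\epsilon}_{\cC^{-z}}^2\gtrsim r^{1-\alpha}=r^z .
\]
By \eqref{bound}, it follows that
\begin{equation}\label{count}
\sup_\epsilon\sup_{t\ge0}\E\,\#\{j:\ I_j\text{ is bad for }y^\epsilon\text{ and meets }[t,t+1]\}\lesssim r^{-z}.
\end{equation}
Being bad is an open condition in $C([0,\infty);H^{-1})$, so \eqref{count} also holds for the limit $y$. For every $r$, the bad intervals cover the singular times. Letting $r\to0$ along a sequence, Fatou's lemma gives (3).

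\emph{Proof of (4).} We have $S_ny^{\rm in}\to y^{\rm in}$ in $\cC^{-z}$, and for fixed $\epsilon$ strong solutions depend continuously on the datum in this space. Hence the following holds with probability at least $1-\epsilon$, once $n(\epsilon)$ is large enough. The strong solution from $S_{n(\epsilon)}y^{\rm in}$ stays within distance $\epsilon$ of $\bar y^\epsilon$ in $\cC^{-z}$ until the time $\inf\{t:\nm{\bar y^\epsilon}_{\cC^{-z}}\ge\epsilon^{-1}\}\wedge\epsilon^{-1}$.

By weak-strong uniqueness, this strong solution equals $y^\epsilon$ while it exists. So \eqref{local} gives $\sup_{t\le\tau_L}\nm{y^\epsilon-\bar y}_{H^{-1}}\to0$ in probability. The pair $(\bar y(\cdot\wedge\tau_L),\tau_L)$ is a measurable function of $W$ which does not depend on $\epsilon$, and the law of $W$ is fixed. Hence this pair converges in law jointly with $(y^\epsilon,W)$ along the chosen sequence. It follows that $y=\bar y$ on $[0,\tau_L]$ for every $L$.

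\emph{Proof of (5).} Take $y^{\rm in}=0$ and $\epsilon=1/j$, and let $t_j$ be an independent time, uniformly distributed on $[0,j]$. Consider the pairs
\[
\big(y^{1/j}(t_j+\cdot),\ W(t_j+\cdot)-W(t_j)\big).
\]
They solve \eqref{reg}. For every $z\in(\frac12,1)$ they satisfy \eqref{bound}, \eqref{tail} and \eqref{count}, because these bounds are uniform in $t$. The proofs of (2) and (3) used nothing else, so a subsequence converges to a global solution with the stated bounds. A time shift by $t$ changes the law of the $j$-th pair by at most $2t/j$ in total variation. The limit is therefore stationary. \qed

\section{Appendix}

\subsection{Preliminaries}\label{prelim}
In the variables $(u,b)$ the semigroup $P_t$ is diagonal, so $\nm{P_tg_\mu}_{L^\infty}\lesssim e^{-(c\mu^2+\lambda^2)t}\nm{g_\mu}_{L^\infty}$. With the norms from the proof of Lemma \ref{ref}, Young's inequality gives, for $1\le q\le q'\le\infty$,
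\begin{equation}\label{schauder}
\nm{\cI g}_{q',\gamma+2-\frac2q+\frac2{q'}}\lesssim\nm g_{q,\gamma},\qquad\nm{P_\cdot h}_{q,\gamma+\frac2q}\lesssim\nm h_{\cC^\gamma}.
\end{equation}
If $g$ is divergence-free, then
\begin{equation}\label{product}
\nm{B(g,g')}_{H^{-1}}\lesssim\nm g_{\cC^{-3/5}}\nm{g'}_{H^{4/5}} .
\end{equation}
This follows by summing $\nm{B(g_{\mu'},g'_\mu)}_{H^{-1}}\lesssim\min\{1,\mu/\mu'\}\nm{g_{\mu'}}_{L^\infty}\nm{g'_\mu}_{L^2}$.

Inequality \eqref{EI} remains true if we subtract from $w$ a divergence-free field $\psi$ which is smooth in space and Lipschitz in time. To see this, expand the square, test the equation for $w$ with $\psi$, and use the antisymmetry of $B(y,\cdot)$.

For fixed $\epsilon$, subtracting $W^\epsilon$ turns \eqref{reg} and \eqref{Ueq} into deterministic systems with smooth lower-order terms. We use the following classical facts about them (see \cite{ST83,LR02}).
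\begin{itemize}
\item A datum in $H^1$ generates a unique maximal strong solution. Locally in time it lies in $CH^1\cap L^2H^2\cap L^1\cC^1$, and it is smooth in space if the datum is. It continues as long as its $L^2L^\infty$-norm is finite.
\item A weak solution which satisfies \eqref{EI} from the initial time coincides with the strong solution.
\item The problem is locally well-posed in $\cC^{-z}$ for $z<1$, with continuous dependence on the datum.
\end{itemize}

Finally, we use two facts on a fixed Wiener chaos. First, all its $L^p(\Omega)$-norms are equivalent \cite{J97}. Second, let $F$ be a random field in such a chaos, indexed by a bounded box, with
\[
\nm{F(x)}_{L^2(\Omega)}\le\lambda^{-c}\mu^\gamma,\qquad\nm{F(x)-F(x')}_{L^2(\Omega)}\le C\mu^C|x-x'|^{1/2}.
\]
Interpolation between these bounds and Kolmogorov's criterion give
\begin{equation}\label{kolm}
\nm{\sup|F|}_{L^p(\Omega)}\lesssim_{p,\gamma'}\lambda^{-c/2}\mu^{\gamma'}\qquad\text{for every }\gamma'>\gamma .
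\end{equation}

\subsection{Details of the stochastic estimates}
We prove Lemma \ref{gauss}. Fix $\vartheta>0$ small in terms of $\kappa$, and write $\gamma+$ for an exponent $\gamma+C\vartheta$. All sums run over non-zero modes. The covariance $c_q(t,s)\triangleq\E[\hat X_{-q}(t)\otimes\hat X_q(s)]$ is even in $q$, and
\[
|c_q|\lesssim(|q|^2+\lambda^2)^{-1}\le\lambda^{-\vartheta}|q|^{-2+},\qquad\E|\hat X_q(t)-\hat X_q(s)|^2\lesssim|t-s| .
\]
Every bound on a stochastic object below involves at least one covariance. It therefore carries a negative power of $\lambda$, which we omit. The symbol $\Gamma_q(r)$ of $P_r\Div$ is odd in $q$, and $|\Gamma_q(r)|\lesssim|q|e^{-c|q|^2r}$, so that $\int_0^\infty|\Gamma_q|\lesssim|q|^{-1}$. We use Minkowski's inequality in all time integrals. We also use the bound $\sum_q|q|^{-\gamma}|l-q|^{-\gamma'}\lesssim|l|^{3-\gamma-\gamma'}$, valid for $\gamma,\gamma'<3<\gamma+\gamma'$ \cite[Lemma 3.10]{ZZ15}.

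We expand products by Wick's formula \cite{J97}. Fully contracted terms are constant in space, so they do not contribute to a mode $l\ne0$. In particular, $Y$ lies in the second chaos. By spatial stationarity, the uncontracted part $F\diamond F'$ of a product satisfies
\begin{equation}\label{wick}
\E|(F\diamond F')^\wedge(l)|^2\lesssim\sum_q\E|\hat F_q|^2\,\E|\hat F'_{l-q}|^2 .
\end{equation}
A contraction across a single kernel $\Gamma$ produces
\[
\Sigma_l^{\mu',\mu}(t,s)\triangleq\sum_q\varphi_{\mu'}(q)\,(\varphi_\mu\Gamma)_{q+l}(t-s)\otimes c_q(t,s).
\]
This vanishes for $l=0$ by parity. The gradient of $\varphi_\mu\Gamma(r)$ in the frequency is $O(e^{-c\mu^2r})$. Hence, for $\mu'\sim\mu$,
\begin{equation}\label{Sigma}
|\Sigma_l^{\mu',\mu}(t,s)|\lesssim|l|\,\mu^{1+}e^{-c\mu^2(t-s)} .
\end{equation}

\emph{Proof of (1).} By \eqref{wick}, $\E|(X\otimes X)^\wedge(l)|^2\lesssim|l|^{-1+}$. Hence $\E|\hat Y_l|^2\lesssim|l|^{-3+}$ and $\E|(X\diamond Y)^\wedge(l)|^2\lesssim|l|^{-2+}$. The first chaos part of $(X\otimes Y)^\wedge(l)$ consists of the terms $\int_0^t\Sigma_l^{\mu',\mu}(t,s)\hat X_l(s)\,ds$, with indices contracted. Using \eqref{Sigma} when $\mu'\gg|l|$, we have
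\[
\sum_{\mu',\mu}\int_0^t|\Sigma_l^{\mu',\mu}|\,ds\lesssim\sum_{|q|\lesssim|l|}|q|^{-2+}|q+l|^{-1}+\sum_{\mu\gg|l|}|l|\mu^{-1+}\lesssim|l|^{0+}.
\]
Thus $\E|(X\otimes Y)^\wedge(l)|^2\lesssim|l|^{-2+}$ and $\E|\hat T_l|^2\lesssim|l|^{-4+}$. At each point, block $\mu$ of $X$, of $X\otimes X$ and of $X\otimes Y$ therefore has $L^p(\Omega)$-norm $O(\mu^{\frac12+})$, $O(\mu^{1+})$ and $O(\mu^{\frac12+})$, respectively. Apply \eqref{kolm} to the first, and Bernstein's inequality with large $p$ to the other two. Summing over $\mu$ gives (1).

\emph{Proof of (2).} For bounded $\mu$ the claim follows from (1), so let $\mu$ be large. It suffices to bound each quantity by $\mu^{-\frac12+}$ in every $L^p(\Omega)$, because there are only polynomially many pairs $(k,l)$. We start with the first four choices of $(F,F')$.
\begin{itemize}
\item By \eqref{wick}, the uncontracted parts have second moment $\lesssim\mu^{3-4+}$.
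\item The contraction in $X\otimes Y$ gives $\int\Sigma_l^{\mu',\mu}\hat X_l$. The contraction of $X$ with the outer factor $X$ in the third chaos part of $T$ gives $\int\Sigma_l^{\mu',\mu}\hat Y_l$. By \eqref{Sigma}, both are $O(|l|\mu^{-1+})$.
\item There remain the contraction of $X$ with an inner factor of $T$, and the single contraction in $Y\otimes Y$. Each is a sum over $k_1+k_2=l$ of time integrals of $\hat X_{k_1}\diamond\hat X_{k_2}$. The integrated coefficients are bounded, respectively, by
\[
\sum_{|q|\approx\mu}|q|^{-2+}\mu^{-1}|q+k_1|^{-1}\lesssim\mu^{-1+},\qquad\sum_{|q+k_1|\approx\mu}|q|^{-2+}\mu^{-2}\lesssim\mu^{-1+}.
\]
So the second moments are $\lesssim\mu^{-2+}\sum_{k_1}|k_1|^{-2+}|l-k_1|^{-2+}\lesssim\mu^{-2+}$.
\end{itemize}
For the fifth choice, $\cN_\times(\phi e_k)$ agrees with $B(X,\phi e_k)+B(\phi e_k,X)$ at frequency $\mu$. So the Fourier coefficient is $\int_0^t\mathfrak k(t,s)\phi(s)\,ds$, where $\mathfrak k$ is obtained by contracting indices in
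\[
\sum_q\varphi_{\mu'}(l-k-q)\hat X_{l-k-q}(t)\otimes(\varphi_\mu\Gamma)_{k+q}(t-s)\otimes\hat X_q(s).
\]
The mean of this expression is $1_{k=l}\Sigma_k^{\mu',\mu}$. By \eqref{Sigma} and Young's inequality, it defines an operator on $L^2(J)$ of norm $O(|k|\mu^{-1+})$. The variance is $\lesssim\mu^{1+}e^{-c\mu^2(t-s)}$. So the centered kernel has Hilbert-Schmidt norm $O(\mu^{-\frac12+})$ in $L^p(\Omega)$.

\emph{Proof of (3).} The quantity inside the norm lies in the second chaos, and it is indexed by $(s,s',h,x)$. It has $O(\mu^{27/10})$ orthogonal Fourier modes, each of variance $O(\mu^{-1+})$. Its $L^2(\Omega)$-norm is thus $O(\mu^{\frac{17}{20}+})$. Since $\frac{17}{20}<\frac78$, \eqref{kolm} and summation over $\mu$ complete the proof. \qed

\end{document}
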